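# Compactness of singular minimal hypersurfaces without an area bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dey proved that singular minimal hypersurfaces of a closed manifold form a compact class if their areas are bounded above and their $p$-th Jacobi eigenvalues are bounded below. We remove the area hypothesis, in every dimension: if the areas diverge, the normalized limit is a stable varifold. In positive Ricci curvature the area bound is therefore automatic, and in ambient dimension at least four it is sublinear in the Morse index. When the areas are bounded, we show that the sheets of the convergence separate across the singular set. As an application, stable minimal hypercones have density bounded by a dimensional constant.

## 1. Introduction

Let $N^{n+1}$ be a closed smooth Riemannian manifold, $n\ge2$. A *minimal hypersurface* in an open set is a relatively closed set $M$ such that the multiplicity-one varifold $|M|$ is stationary with support $M$, and $\mathcal H^{n-2}(\operatorname{sing}M)=0$. Here $\operatorname{reg}M$ is the smoothly embedded part and $\operatorname{sing}M$ is the rest. Put
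$$V=|A|^2+\operatorname{Ric}(\nu,\nu),\qquad Q(X)=\int_M|\nabla^\perp X|^2-V|X|^2,$$
where $X$ is a normal field with compact support in $\operatorname{reg}M$.

For $\alpha\ge0$, we write $\lambda_p(M)\ge-\alpha$ if $Q+\alpha\|\cdot\|_{L^2}^2$ is not negative definite on any $p$-dimensional space. This agrees with the definition in [D], by [D, Theorem 3.5]. The condition $\operatorname{Ind}M\le I$ is the case $p=I+1$, $\alpha=0$.

### Previous results

Extending Sharp [Sh] and Ambrozio–Carlotto–Sharp [ACS], Dey proved the following.

**Theorem** ([D, Theorem 1.2 and Remark 6.1]). *Let $M_k\subset N$ be connected minimal hypersurfaces with $\lambda_p(M_k)\ge-\alpha$ and $\mathcal H^n(M_k)\le\Lambda$. Along a subsequence, $|M_k|\to m|M|$, where $m\in\mathbb N$, $\lambda_p(M)\ge-\alpha$ and $\dim\operatorname{sing}M\le n-7$. The convergence is smooth on $\operatorname{reg}M$ away from at most $p-1$ points.*

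For finite index, the hypothesis on the singular set can be relaxed by Wickramasekera's theory [Wi]. Song [So] and Aiex–McCurdy–Minter [AMM] bounded the size of the singular set. Compactness theory has also been extended to stable immersions [Be, MX, WZ]. All these results assume an area bound.

The results I know that dispense with an area bound are low-dimensional.

* In three-manifolds of positive scalar curvature, Chodosh–Ketover–Maximo [CKM] bounded the area of connected surfaces in terms of the index. Caniato [Ca] made the bound linear for orientable two-sided surfaces.
* Dipierro–Serra–Tsiamis–Valdinoci [DSTV, Theorem 4.4] proved compactness, without a density bound, for stable hypercones in $\mathbb R^8$ with smooth embedded links.

The compactness arguments in [CKM, DSTV] use pointwise curvature estimates coming from the stable Bernstein theorem, which is false for $n\ge7$.

Convergence with multiplicity near singular points has been analysed for $n=7$ [E] and near cones with an isolated singularity [EM]. Wang [Wa, Proposition 3.1] showed that, for stable hypersurfaces, being far from higher multiplicity passes to smaller scales.

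### New results

**Theorem 1.** *Let $M_k\subset N$ be connected minimal hypersurfaces with $\lambda_p(M_k)\ge-\alpha$. No area bound is assumed. Along a subsequence, one of the following holds.*

**(i)** *The areas are bounded, and $|M_k|\to m|M|$ as in Dey's theorem. Moreover, there is a set $\mathcal Y\subset M$ of at most $p-1$ points with the following property. Every point of $M\setminus\mathcal Y$, **singular or not**, is the centre of a ball $B$ such that, for large $k$,*
$$M_k\cap B=M_k^1\sqcup\dots\sqcup M_k^m,$$
*where each $M_k^j$ is a minimal hypersurface in $B$ and $|M_k^j|\to|M\cap B|$.*

**(ii)** *The areas tend to infinity, and $|M_k|/\mathcal H^n(M_k)$ converges to a stationary varifold $W$ of mass one which is **stable**: $\delta^2W(X,X)\ge0$ for every smooth vector field $X$. In addition,*
$$\int\operatorname{Ric}(\nu_T,\nu_T)f^2\,dW(x,T)\le\int|\nabla^Tf|^2\,dW(x,T)\qquad\text{for all }f\in C^1(N),\tag{1.1}$$
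*where $\nu_T$ is a unit normal to the hyperplane $T$.*

**Theorem 2.** *Suppose $\operatorname{Ric}_N>0$. Every minimal hypersurface $M\subset N$ with $\lambda_p(M)\ge-\alpha$ has area at most $C(N,p,\alpha)$. Thus Dey's theorem holds in $N$ with its area hypothesis deleted. More precisely,*
$$\mathcal H^n(M)\le C(N)\big(p^{6/(n+1)}+\alpha^3\big)\qquad(n\ge6),\tag{1.2}$$
$$\mathcal H^n(M)\le C(N)\big(p^{3/(n+1)}+\alpha^{3/2}\big)\qquad(3\le n\le6).\tag{1.3}$$

**Corollary 3.** *For each $n$ there is a constant $C(n)$ with the following properties.*

**(a)** *Every stable minimal hypercone $\mathbf C\subset\mathbb R^{n+1}$ satisfies $\mathcal H^n(\mathbf C\cap B_1)\le C(n)$. The link may be singular.*

**(b)** *Let $M\subset\mathbb R^{n+1}$ be a connected stable minimal hypersurface with Euclidean area growth. Then its tangent cones at infinity have multiplicity one, and $\mathcal H^n(M\cap B_R)\le C(n)R^n$ for all $R$.*

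Totally geodesic subtori of a flat torus show that alternative (ii) occurs, and that $\operatorname{Ric}\ge0$ does not suffice in Theorem 2. I do not claim that the exponents are optimal. Only (1.3) uses the stable Bernstein theorems.

The main new tool is Proposition 3.1: every embedded minimal hypersurface satisfies the stability inequality, up to an error that is small wherever another sheet is nearby. Its proof uses a two-point argument for the inscribed radius, in the spirit of Andrews [An] and Brendle [Br], and of Ilmanen's treatment of the distance between minimal hypersurfaces [I]. Niu [Ni] recently combined the inscribed radius with a weighted volume estimate for hypersurfaces of positive constant mean curvature. The stability radius in §2 comes from [So]. In §5 we combine Bochner's formula with stability as in [SY, CSZ], and select almost conical scales as in [CN].

## 2. Preliminaries

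In §§2–4, $C$ depends only on $N$. Fix a sufficiently small radius $r_N\le1$ below the injectivity radius. In a ball $B$ of radius at most $r_N$, the hypersurface $\operatorname{reg}M$ is two-sided, because it is properly embedded in the simply connected manifold $B\setminus\operatorname{sing}M$. We call $M$ *$\alpha$-stable* in $B$ if
$$\int_MV\varphi^2\le\int_M|\nabla\varphi|^2+\alpha\varphi^2\qquad\text{for all }\varphi\in\operatorname{Lip}_c(B\cap\operatorname{reg}M).\tag{2.1}$$

We use four known facts.

**(F1) Monotonicity.** The quantity $\theta(x,t)=e^{Ct}t^{-n}\mathcal H^n(M\cap B_t(x))$ is nondecreasing for $t\le r_N$. In particular, if $M$ is closed in $N$ with area $\mathbf a$, then $\mathcal H^n(M\cap B_t(x))\le C\mathbf a t^n$.

**(F2) Connectedness** [I, Theorem A]. The closures of the components of $\operatorname{reg}M$ form a locally finite family of pairwise disjoint minimal hypersurfaces. In particular, $\operatorname{reg}M$ is connected if $M$ is.

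**(F3) Compactness** ([SS]; see [D, §4 and Remark 6.5] for $\alpha>0$). Consider $\alpha$-stable minimal hypersurfaces with locally bounded areas, for smoothly converging metrics. A subsequence converges as varifolds and locally in Hausdorff distance. The support of the limit is a minimal hypersurface whose singular set has dimension at most $n-7$, and is empty if $n\le6$. Over the regular part the convergence is smooth, with finitely many sheets. In particular, every $\alpha$-stable hypersurface has this regularity.

**(F4) Maximum principle** [Wh, Theorem 1]. Let $f$ be smooth near $y\in M$, with $Df(y)\ne0$. If $f|_M$ has a local minimum at $y$, then the trace of $D^2f(y)$ on $Df(y)^\perp$ is nonnegative. The point $y$ may be singular.

**Cutoffs.** Let $S\subset\operatorname{sing}M$ be compact with $\mathcal H^d(S)=0$. Suppose $w\ge0$ satisfies $\int_{M\cap B_t(x)}w=O(t^{d+2})$ uniformly for $x\in S$. Then there are Lipschitz functions $0\le\zeta_i\le1$, vanishing near $S$ and equal to $1$ outside its $1/i$-neighbourhood, such that
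$$\int_Mw|\nabla\zeta_i|^2\to0.\tag{2.2}$$
To construct them, cover $S$ by finitely many small balls with $\sum t_j^d$ small, and take the minimum of the usual radial cutoffs. This always applies with $w=1$ and $d=n-2$. Where $M$ is $\alpha$-stable, (F3) shows that it also applies whenever $\int_{M\cap B_t}w=O(t^{n-2})$.

**The stability radius.** Let $M$ be closed in $N$, with area $\mathbf a$ and $\lambda_p(M)\ge-\alpha$. Put $r_0=r_N(1+\alpha)^{-1/2}$ and
$$r(x)=\sup\{t\in[0,r_0]:M\text{ is $\alpha$-stable in }B_t(x)\},\qquad x\in N.$$
This function is 1-Lipschitz, and it is positive on $\operatorname{reg}M$. Inequality (2.1) cannot fail in $p$ disjoint balls. Taking a maximal $2s$-separated subset of $\{r<s\}$ therefore shows that
$$\{r<s\}\text{ is covered by at most $p-1$ balls of radius }2s\qquad(0<s\le r_0).\tag{2.3}$$
Hence $\operatorname{vol}\{r<s\}\le Cps^{n+1}$. Summing over dyadic scales below $\min\{r_0,p^{-1/(n+1)}\}$ gives
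$$\int_Nr^{-\beta}\le C_\beta\big(p^{\beta/(n+1)}+\alpha^{\beta/2}\big)\qquad(0<\beta<n+1).\tag{2.4}$$

We need the Schoen–Simon–Yau estimate with linear dependence on the area.

**Lemma 2.1.** $\displaystyle\int_Mr^4\big(|A|^4+|\nabla A|^2\big)\le C\mathbf a$.

*Proof.* Suppose $M$ is $\alpha$-stable in $B_{2t}$, where $2t\le r_0$. Then $1+\alpha\le t^{-2}$. By (2.2), inequality (2.1) holds for ambient Lipschitz test functions. Thus
$$\int_{M\cap B_{3t/2}}|A|^2\le Ct^{-2}\mathcal H^n(M\cap B_{2t}).\tag{2.5}$$

Write $u=|A|$. The Simons and refined Kato inequalities [SSY, §1] give
$$\tfrac12\Delta u^2\ge|\nabla A|^2-u^4-C(1+u^2),\qquad|\nabla A|^2\ge(1+\tfrac1n)|\nabla u|^2-C.$$
Let $\varphi\in\operatorname{Lip}_c(B_{2t}\cap\operatorname{reg}M)$. Integrate the first inequality against $\varphi^2$, and add (2.1) applied to $u\varphi$. The quartic and mixed terms cancel, leaving
$$\int(|\nabla A|^2-|\nabla u|^2)\varphi^2\le C\int(1+u^2)\big(|\nabla\varphi|^2+t^{-2}\varphi^2\big).$$
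By the Kato inequality, the right side also bounds $\int|\nabla A|^2\varphi^2$, after increasing $C$. By (2.1), it then bounds $\int u^4\varphi^2$.

By (2.5) and (F1), we may use (2.2) with $w=1+u^2$. So $\varphi$ need not vanish near the singular set. Taking a cutoff between $B_t$ and $B_{3t/2}$ gives
$$t^4\int_{M\cap B_t}\big(|A|^4+|\nabla A|^2\big)\le C\mathcal H^n(M\cap B_{2t}).$$

By Vitali's lemma, there are disjoint balls $B_{r(x_i)/20}(x_i)$ whose fivefold dilates cover $\{r>0\}$. Since $r$ is 1-Lipschitz, it is comparable to $r(x_i)$ on $B_{r(x_i)/2}(x_i)$, and these larger balls have bounded overlap. Apply the last estimate with $t=r(x_i)/4$ and sum. ∎

## 3. An almost-stability inequality

In this section $M$ is any closed minimal hypersurface in $N$. No spectral or area bound is assumed.

Let $\Sigma$ be the double cover of $\operatorname{reg}M$ consisting of pairs $(x,\nu)$, with $\nu$ a unit normal. We abbreviate $(x,\nu)$ to $x$. Define
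$$F(x,t)=\exp_x(t\nu),\qquad h(x)=\sup\{t\ge0:\operatorname{dist}(F(x,t),M)=t\}.$$
Then $\operatorname{dist}(F(x,t),M)=t$ for all $t\in[0,h(x)]$.

**Proposition 3.1.** *There are $\delta\in(0,\frac12)$ and $C$, depending only on $N$, with the following property. Let $K\ge1+|A|$ be any locally Lipschitz function on $\Sigma$, and set*
$$\omega=\min\{1,hK/\delta\},\qquad E=K^2+K^{-2}\big(|\nabla A|^2+|\nabla K|^2\big).$$
*Then every $\phi\in\operatorname{Lip}_c(\Sigma)$ satisfies*
$$\int_\Sigma V\phi^2\le\int_\Sigma|\nabla\phi|^2+C\int_\Sigma\omega E\phi^2.\tag{3.1}$$
*Moreover, every Borel function $u\ge0$ on $N$ satisfies*
$$\int_\Sigma\int_0^{\delta\omega/K}u(F(x,t))\,dt\,dx\le2\int_Nu.\tag{3.2}$$

The constants in the next two subsections are independent of $\delta$, provided $\delta$ is small.

### 3.1. Normal coordinates and regularity of $h$

For $0\le t\le4\delta/K$, the map $F$ is a local diffeomorphism, and it pulls the metric back to $dt^2+g_t$. Let $A_t=-D\partial_t$ be the shape operator of the level sets, so that $A_0=A$. Identify tangent spaces along normal geodesics by parallel transport. The Riccati equation $A_t'=A_t^2+\operatorname{Rm}(\cdot,\partial_t)\partial_t$, with $\operatorname{tr}A=0$, gives
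$$\begin{gathered}|A_t-A|\le CtK^2,\qquad\operatorname{tr}A_t=tV+O(t^2K^3),\\ dF(X)=X-tAX+O(t^2K^2|X|)\qquad(X\in T\Sigma).\end{gathered}\tag{3.3}$$
In particular, the Jacobian of $F$ is at least $1/2$. Since $F$ is injective on $\{0<t<h\}$ and $\delta\omega/K=\min\{h,\delta/K\}$, this proves (3.2).

The difference of connections $\Gamma_t=\nabla^{g_t}-\nabla^{g_0}$ satisfies
$$|\Gamma_t|\le Ct\,(K^2+|\nabla A|).\tag{3.4}$$
Indeed, $dF(X)$ is the Jacobi field with initial data $(X,-AX)$. Hence
$$g_t-g_0=t\,(T_0+T_1*A+t\,T_2*A*A),$$
where the tensors $T_i$ are determined by $N$ and depend smoothly on $t$ and $(x,\nu)$. Differentiating along $\Sigma$ and using $|D\nu|\le K$ gives (3.4).

**Lemma 3.2.** *The function $\min\{hK,2\delta\}$ is positive and locally Lipschitz. On the open set $U=\{hK<2\delta\}$, the function $h$ is locally semiconcave. For each $x\in U$ there is a point $y\in M$, $y\ne x$, with $d(F(x,h(x)),y)=h(x)$.*

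*Proof.* Fix $x_0\in\Sigma$. Put $t_0=3\delta/K(x_0)$ and
$$G(x,t,y)=d(F(x,t),y)^2-t^2.$$
Let $x$ be near $x_0$ and $0\le t\le t_0$. The restriction of $G(x,t,\cdot)$ to $M$ vanishes to first order at $x$, and its Hessian there is $2(I-tA)+O(t^2)\ge I$. Hence there is a fixed ambient neighbourhood $O$ of $x_0$ such that $G(x,t,y)\ge0$ for all $y\in M\cap O$ and all such $x,t$.

Keep $x$ in a small compact neighbourhood of $x_0$ lying over $O$. Then $h(x)>0$. If $h(x)<t_0$, compactness gives $y\in M\setminus O$ with $G(x,h(x),y)=0$.

Consider any zero of $G$ with $t\le t_0$ and $y\notin O$. At the point $F(x,t)$, put $a=\partial_tF$ and $b=Dd(\cdot,y)$. These unit vectors are distinct, since $a=b$ would force $y=x$. Thus
$$\partial_tG=2t(\langle a,b\rangle-1)<0.$$
The set of these zeros is compact. By the implicit function theorem, the equation $G(\cdot,\tau(\cdot),y)=0$ therefore defines functions $\tau$ on balls of a fixed radius, with a uniform $C^2$ bound. Each satisfies $\tau\ge h$, because $G<0$ for $t$ slightly larger than $\tau$.

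At every point near $x_0$, the function $\min\{h,t_0\}$ is touched from above by such a $\tau$ or by the constant $t_0$. It is therefore semiconcave, and hence locally Lipschitz. Since $2\delta/K<t_0$ near $x_0$, all the assertions follow. ∎

### 3.2. The differential inequality

On $U$, put $P=I+4hA$. This tensor is locally Lipschitz and positive definite.

**Lemma 3.3.** *If a smooth function $\psi$ touches $h$ from below at $x\in U$, then at $x$*
$$\langle P,\nabla^2\psi\rangle\le-hV+C\big(K|\nabla\psi|^2+h^2KE\big).\tag{3.5}$$

*Proof.* Write $h=h(x)$ and $z(x')=F(x',\psi(x'))$. Take $y$ from Lemma 3.2, and define $a\ne b$ at $z(x)$ as in its proof. For $x'$ near $x$ we have $0<\psi(x')\le h(x')$. Thus
$$\Phi(x',y'):=d(z(x'),y')-\psi(x')\ge0\quad\text{for }y'\in M,\qquad\Phi(x,y)=0.$$

*First derivatives.* Define $w\perp a$ by $\langle w,dF(X)\rangle=d\psi(X)$ for $X\in T_x\Sigma$. Then $|w|\le2|\nabla\psi|$, and the vectors
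$$dz(X)=dF(X)+d\psi(X)\,a$$
span $(a-w)^\perp$. Since $\Phi(\cdot,y)$ is critical at $x$, these vectors are also orthogonal to $a-b$. As $b\ne a$ is a unit vector, it follows that
$$b=\frac{(|w|^2-1)a+2w}{1+|w|^2},\qquad|a+b|\le2|w|.\tag{3.6}$$
Let $\mathsf R$ be the reflection in $(a-b)^\perp$. It exchanges $a$ and $b$ and fixes $dz(X)$. So the component of $dz(X)$ orthogonal to $b$ is $\mathsf R\,dF(X)$.

*Choice of directions.* Let $e_1,\dots,e_n$ be an orthonormal basis with $Ae_i=\kappa_ie_i$. Put
$$X_i=\sqrt{1+4h\kappa_i}\;e_i,\qquad Y_i=dF(X_i)=(1+h\kappa_i)e_i+O(h^2K^2).$$
Then $\sum_iX_i\otimes X_i=P$. By (3.3),
$$\sum_iA_h(Y_i,Y_i)=h\big(3|A|^2+\operatorname{Ric}(\nu,\nu)\big)+O(h^2K^3).\tag{3.7}$$

Let $\gamma:[0,h]\to N$ be the minimizing geodesic from $y$ to $z(x)$. Let $v_i\in T_yN$ be the parallel transport of $\mathsf Re_i$ along $\gamma$. The $v_i$ form an orthonormal basis of $\gamma'(0)^\perp$.

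Let $J_i$ be the normal field along $\gamma$ that interpolates linearly, in a parallel frame, from $v_i$ to $\mathsf RY_i$. Write
$$I_i=\int_0^h|J_i'|^2-\langle\operatorname{Rm}(J_i,\gamma')\gamma',J_i\rangle.$$
Since $\int_0^h|J_i'|^2=|Y_i-e_i|^2/h$, we obtain
$$\sum_iI_i=h\big(|A|^2-\operatorname{Ric}(b,b)\big)+O(h^2K^3).\tag{3.8}$$
By (3.6), $\operatorname{Ric}(b,b)=\operatorname{Ric}(\nu,\nu)+O(h+|w|)$.

*Second derivatives.* Define a smooth function near $y$ in $N$ by
$$f(\exp_y\xi)=\Phi\Big(\exp_x^\Sigma\Big(\sum_i\langle\xi,v_i\rangle X_i\Big),\ \exp_y\xi\Big).$$
It is nonnegative on $M$, vanishes at $y$, and has $Df(y)=-\gamma'(0)$. By (F4),
$$\sum_iD^2f(v_i,v_i)\ge0.\tag{3.9}$$

In the metric $dt^2+g_t$, the curve $\sigma\mapsto z(\exp_x^\Sigma\sigma X_i)$ has initial acceleration
$$z_i''=\big(\nabla^2\psi(X_i,X_i)+A_h(Y_i,Y_i)\big)a+\eta_i,$$
where
$$\eta_i=dF\big(\Gamma_h(X_i,X_i)\big)-2\,d\psi(X_i)\,A_hY_i$$
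is orthogonal to $a$. The second variation of length and the index lemma give
$$D^2f(v_i,v_i)\le I_i+\langle b,z_i''\rangle-\nabla^2\psi(X_i,X_i).$$
Sum over $i$, use (3.6) and (3.9), and multiply by $(1+|w|^2)/2$. The result is
$$\langle P,\nabla^2\psi\rangle\le\frac{1+|w|^2}{2}\sum_iI_i-\frac{1-|w|^2}{2}\sum_iA_h(Y_i,Y_i)+\sum_i\langle w,\eta_i\rangle.$$

The sums (3.7) and (3.8) are both $O(hK^2)$, and hence $O(K)$. Inserting them and using (3.4), we get
$$\langle P,\nabla^2\psi\rangle\le-hV+C\Big(h^2K^3+K|\nabla\psi|^2+h(K^2+|\nabla A|)|\nabla\psi|\Big).$$
Young's inequality applied to the last term gives (3.5). ∎

### 3.3. Proof of (3.1)

The distributional Hessian of the semiconcave function $h$ is a measure with nonpositive singular part. By Alexandrov's theorem, $h$ has a second-order Taylor expansion almost everywhere, whose Hessian is the density of the absolutely continuous part. At such a point, apply Lemma 3.3 to the Taylor polynomial minus $\varepsilon\,d(x,\cdot)^2$, and let $\varepsilon\to0$.

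Since $P>0$, inequality (3.5) holds for $\psi=h$ as an inequality of measures. Also $|\operatorname{div}P|\le C(K|\nabla h|+h|\nabla A|)$. Therefore
$$\operatorname{div}(P\nabla h)\le-hV+C\big(K|\nabla h|^2+h^2KE\big)\qquad\text{weakly on }U.$$

Test this with $(1-\omega)\phi^2/h$, which is nonnegative, Lipschitz and compactly supported in $U$. Put $Z=\nabla\log h$. On $\{\omega<1\}$ we have $hK=\delta\omega$ and $\nabla\omega=\omega(Z+\nabla\log K)$. With all integrals taken over $\{\omega<1\}$, we obtain
$$\begin{aligned}\int(1-\omega)V\phi^2\le{}&\int(1-\omega)\Big[2\phi P(Z,\nabla\phi)-\phi^2P(Z,Z)+C\delta\omega\phi^2|Z|^2\Big]\\&-\int\omega\phi^2P(Z,Z+\nabla\log K)+C\int\omega E\phi^2.\end{aligned}$$

Here $|P-I|\le4\delta\omega$. For small $\delta$, completing the square bounds the bracket by $(1+C_1\delta\omega)|\nabla\phi|^2$, with $C_1$ independent of $\delta$. Fix $\delta$ so that also $C_1\delta\le1$. Then $(1-\omega)(1+C_1\delta\omega)\le1$.

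In the second line, completing the square gives
$$-P(Z,Z+\nabla\log K)\le|\nabla\log K|^2\le E.$$
Adding the inequality $\int_\Sigma\omega V\phi^2\le C\int_\Sigma\omega E\phi^2$ proves (3.1). ∎

## 4. Removing the area bound

Let $M$ have area $\mathbf a$ and satisfy $\lambda_p(M)\ge-\alpha$. If $K\ge1/r$, the segments in (3.2) have length at most $r/2$. Since $r$ is 1-Lipschitz, (3.2) gives
$$\int_{\Sigma\cap\{r\ge s\}}\frac{\omega}{K}\,r^{-\beta}\le C_\beta\int_{N\cap\{r\ge s/2\}}r^{-\beta}\qquad(s\ge0,\ \beta>0).\tag{4.1}$$

**Lemma 4.1.** *Let $L\ge1$ and $s\ge0$. If $\phi\in\operatorname{Lip}_c(\Sigma)$ vanishes on $\{r<s\}$ and $|\phi|\le1$, then*
$$\int_\Sigma\big(V\phi^2-|\nabla\phi|^2\big)\le CL^3\int_{N\cap\{r\ge s/2\}}r^{-6}+CL^{-2}\mathbf a.\tag{4.2}$$

*Proof.* Apply Proposition 3.1 with $K=Lr^{-2}+|A|$. Since $|\nabla K|\le2K^2+|\nabla A|$, we have
$$E\le9K^2+3L^{-2}r^4|\nabla A|^2.$$
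Where $|A|\le Lr^{-2}$, we have $\omega K^2\le8L^3(\omega/K)r^{-6}$. Elsewhere, $\omega K^2\le4|A|^2\le4L^{-2}r^4|A|^4$. Hence
$$\omega E\le CL^3\,\frac\omega K\,r^{-6}+CL^{-2}r^4\big(|A|^4+|\nabla A|^2\big).$$
Integrate over $\{r\ge s\}$, using (4.1) and Lemma 2.1. ∎

### Proof of Theorem 1 when the areas are unbounded

Pass to a subsequence along which $\mathbf a_k=\mathcal H^n(M_k)\to\infty$ and $W_k=|M_k|/\mathbf a_k\to W$. The limit is stationary and has mass one.

Fix a small $s>0$, and apply (2.3) to $M_k$. About each centre, take the radial cutoff that equals $0$ up to radius $2s$, equals $1$ beyond radius $2\sqrt s$, and is affine in the logarithm of the radius in between. Take the minimum of these functions, and multiply it by a cutoff (2.2) for $\operatorname{sing}M_k$. By (F1), we obtain $\chi_k\in\operatorname{Lip}_c(\operatorname{reg}M_k)$, with values in $[0,1]$ and vanishing on $\{r<s\}$, such that
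$$\mathcal H^n(M_k\cap\{\chi_k\ne1\})+\int_{M_k}|\nabla\chi_k|^2\le\frac{Cp\,\mathbf a_k}{|\log s|}.\tag{4.3}$$

For a stationary varifold, the second variation along $X$ is the integral of
$$q(X)=(\operatorname{div}_TX)^2+\sum_i|(D_iX)^\perp|^2-\sum_{i,j}\langle D_iX,e_j\rangle\langle D_jX,e_i\rangle-\sum_i\langle\operatorname{Rm}(X,e_i)e_i,X\rangle,$$
where $\{e_i\}$ is an orthonormal basis of $T$. For smooth $X$, this is a continuous function of $(x,T)$.

Normalize so that $|X|\le1$, and put $\phi=\chi_k\langle X,\nu\rangle$. Since $\chi_kX$ has compact support in the regular part, the classical second variation formula gives
$$\int_{M_k}q(\chi_kX)=\frac12\int_{\Sigma_k}\big(|\nabla\phi|^2-V\phi^2\big).$$
Also,
$$|q(\chi_kX)-q(X)|\le C_X\big(\mathbf 1_{\{\chi_k\ne1\}}+|\nabla\chi_k|^2\big)$$
almost everywhere. Combining (4.2) and (4.3), we find
$$\delta^2W_k(X,X)\ge-\frac{CL^3s^{-6}}{\mathbf a_k}-\frac C{L^2}-\frac{C_X\,p}{|\log s|}.$$
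Let $k\to\infty$, then $L\to\infty$ and $s\to0$. This gives $\delta^2W(X,X)\ge0$. The same argument with $\phi=\chi_kf$ gives (1.1). Connectedness of $M_k$ was not used. ∎

### Proof of Theorem 2

Let $\operatorname{Ric}\ge\kappa>0$. A sequence with fixed $p,\alpha$ and unbounded areas would contradict (1.1) with $f=1$. This proves the first assertion.

Let $n\ge6$. Apply (4.2) with $s=0$ and $\phi=\zeta_i$, the cutoffs (2.2) for $\operatorname{sing}M$. Letting $i\to\infty$ and using (2.4) gives
$$2\kappa\mathbf a\le CL^3\big(p^{6/(n+1)}+\alpha^3\big)+CL^{-2}\mathbf a.$$
Choosing $L$ with $CL^{-2}\le\kappa$ proves (1.2).

Let $3\le n\le6$. Complete two-sided stable minimal immersions of hypersurfaces into $\mathbb R^{n+1}$ are flat, by [CL], [CLMS], [Ma] and [HLW] for $n=3,4,5,6$ respectively. In a ball where it is $\alpha$-stable, $M$ is smooth and two-sided. Since $\alpha r^2\le1$, the standard point-picking argument and interior estimates give
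$$|A|\le Cr^{-1},\qquad|\nabla A|\le Cr^{-2}.$$
We may therefore take $K=C_0/r$ in Proposition 3.1, with $C_0=C_0(N)$ large. Then $\omega E\le C(\omega/K)r^{-3}$. Testing with $\zeta_i$ and using (4.1) gives $2\kappa\mathbf a\le C\int_Nr^{-3}$. Now (2.4) proves (1.3). ∎

## 5. Separation of sheets across the singular set

**Proposition 5.1.** *Let $M_k$ be $\alpha$-stable minimal hypersurfaces in a ball $B_{3s}$, where $3s\le r_N$, and suppose $|M_k|\to m|M|$. For large $k$, the set $M_k\cap B_{s/4}$ is a disjoint union of $m$ minimal hypersurfaces, each converging to $M\cap B_{s/4}$ with multiplicity one.*

For $n\le6$ this follows from (F3), so assume $n\ge7$. Constants may now depend on $N$, $\alpha$, $s$ and $\sup_k\mathcal H^n(M_k\cap B_{2s})$, but not on $k$.

On $M_k\cap B_s$, the squared distance to the centre has Laplacian at least $n$. This gives a Poincaré inequality for compactly supported functions. Together with the Michael–Simon inequality [MS], it yields
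$$\|f\|_{L^2}+\|f\|_{L^{2n/(n-2)}}\le C\|\nabla f\|_{L^2},\qquad f\in\operatorname{Lip}_c(B_s\cap\operatorname{reg}M_k).\tag{5.1}$$

In Steps 1–3, $u$ is any bounded harmonic function of finite energy on $B_s\cap\operatorname{reg}M_k$, and $v=|\nabla u|$. The constants do not depend on $u$.

### Step 1. Energy does not concentrate

We claim that every ambient Lipschitz function $\varphi$ with compact support in $B_s$ satisfies
$$\|v\varphi\|_{L^{2n/(n-2)}}^2+\int|\nabla(v\varphi)|^2\le C\int v^2\big(|\nabla\varphi|^2+\varphi^2\big).\tag{5.2}$$

Since $A$ is trace-free, the Gauss equation and Bochner's formula give
$$\tfrac12\Delta v^2\ge|\nabla v|^2-\big(\tfrac{n-1}n|A|^2+C\big)v^2.$$
If $\varphi$ vanishes near the singular set, integration by parts gives
$$\int|\nabla(v\varphi)|^2\le\int v^2|\nabla\varphi|^2+\int\big(\tfrac{n-1}n|A|^2+C\big)v^2\varphi^2.$$
Absorbing the curvature term by (2.1), and then using (5.1), proves (5.2) for such $\varphi$.

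Because $u$ is bounded, Caccioppoli's inequality extends across the singular set by (2.2) with $w=1$. It shows that $\int_{M_k\cap B_t(x)}v^2=O(t^{n-2})$, locally uniformly in $x$. Thus (2.2) applies with $w=v^2$, and this removes the restriction on $\varphi$.

### Step 2. Energy decays

Put
$$D(x,t)=t^{2-n}\int_{M_k\cap B_t(x)}v^2.$$
We claim that there are $\mu>0$ and $s_0\in(0,s/4)$ such that
$$D(x,t)\le Ct^{2\mu}\|\nabla u\|_{L^2}^2\qquad(x\in M_k\cap B_{s/2},\ t\le s_0).\tag{5.3}$$
By iteration, it suffices to find $J$ and $s_0$ such that $D(x,2^{-J}t)\le\frac12D(x,t)$ whenever $t\le s_0$.

Suppose this is impossible. For each large $J$, choose a counterexample $(k,u,x,t)$ with $t\le1/J$. Put $\ell=\lfloor J^{1/4}\rfloor$, and for $0\le j<J$ define
$$a_j=\log\frac{D(x,2^{-j}t)}{D(x,2^{-j-1}t)},\qquad b_j=\theta(x,2^{-j}t)-\theta(x,2^{-j-\ell}t).$$
These numbers satisfy
$$a_j\ge-(n-2)\log2,\qquad\sum_ja_j\le\log2,\qquad b_j\ge0,\qquad\sum_jb_j\le C\ell.$$
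Hence some $j$ has $a_j+\sqrt J\,b_j\le CJ^{-1/4}$. For this $j$, we have $a_j\le o(1)$ and $b_j=o(1)$.

Rescale $B_{2^{-j}t}(x)$ to the unit ball, and normalize $u$ to have energy $1$ there. Its energy in $B_{1/2}$ is then at least $2^{2-n}-o(1)$. Inequality (5.2) is preserved under this rescaling.

By (F3), a subsequence of the rescaled hypersurfaces converges. The limit has constant density ratios, so its support is a Euclidean cone $\mathbf C$ in $B_1$. By (F2), $\operatorname{reg}\mathbf C$ is connected. It is also two-sided, so the approximating sheets over its compact subsets are ordered.

Subtract a constant from $u$ on each sheet, and pass to a further subsequence. We obtain finitely many harmonic functions on $\operatorname{reg}\mathbf C$, of total energy at most $1$. By (5.2) and Hölder's inequality, no energy is lost near $\operatorname{sing}\mathbf C\cap\overline B_{1/2}$. So their total energy in $B_{1/2}$ is at least $2^{2-n}$. One of them, still called $u$, therefore satisfies
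$$D(0,\tfrac12)\ge D(0,1)>0.\tag{5.4}$$
By (5.2), $\nabla v$ is square integrable on $\operatorname{reg}\mathbf C\cap B_t$ for every $t<1$.

The position vector $x$ is tangent to $\mathbf C$. The field
$$Y=2\langle x,\nabla u\rangle\nabla u-v^2x$$
satisfies $\operatorname{div}Y=(2-n)v^2$.

We may integrate this identity against a compactly supported ambient test function, despite the singular set. To see this, multiply the test function by $\zeta_i\,\chi(v/R)$, where $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. For fixed $R$, the field is bounded on the support, so the error from $\zeta_i$ tends to zero. The error from $\chi$ is at most $C\int_{B_t\cap\{v\ge R\}}v|\nabla v|$ for some $t<1$, and this tends to zero as $R\to\infty$.

Radial test functions now give
$$D(0,1)-D(0,\tfrac12)=2\int_{\mathbf C\cap(B_1\setminus B_{1/2})}|x|^{-n}\langle x,\nabla u\rangle^2.$$
By (5.4), $u$ is radially constant on this annulus. It therefore defines a harmonic function of finite energy on the regular part of the link. Testing its equation with $\zeta_i\arctan u$, where the $\zeta_i$ are cutoffs on the link, gives
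$$\int\frac{|\nabla u|^2}{1+u^2}=0.$$
Thus $\nabla u=0$ on the annulus, and hence everywhere by unique continuation. This contradicts (5.4), and (5.3) follows.

### Step 3. Paths leading away from the singular set

Define the regularity scale $\rho(x)$ as the supremum of $t\le s$ such that $M_k\cap B_t(x)$ is regular with $|A|\le1/t$. This function is 1-Lipschitz.

We use the standard fact that limits of embedded minimal hypersurfaces with bounded curvature and area are smooth and embedded. In particular, points where $\rho$ is bounded below can only converge to regular points of the limit.

**Claim.** *There are $C_2$ and $s_1>0$ with the following property. If $x\in B_{s/2}\cap\operatorname{reg}M_k$ and $\rho(x)\le s_1$, then a path in $\operatorname{reg}M_k$ of length at most $C_2\rho(x)$ joins $x$ to a point $x'$ with $\rho(x')=2\rho(x)$. Along this path, $\rho(x)/C_2\le\rho\le2\rho(x)$.*

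Otherwise, take counterexamples $x_i$ for $C_2=i$ and $s_1=1/i$. Rescale about $x_i$ so that $\rho(x_i)=1$. By (F1) and (F3), a subsequence converges to a stable minimal hypersurface $M_\infty\subset\mathbb R^{n+1}$ with Euclidean area growth, possibly with multiplicity. The origin is a regular point. Let $S$ be the component of $\operatorname{reg}M_\infty$ containing it.

Blow down $M_\infty$ and $\overline S$ along the same sequence. By monotonicity, the limit of $\overline S$ has positive mass. Its support therefore contains a regular point of the limit of $M_\infty$. By the smooth convergence in (F3), $S$ contains points at which the regularity scale of $M_\infty$ is arbitrarily large.

Join the origin, by a path in $S$, to a point where this scale exceeds $4$. This compact path lifts to the approximating hypersurfaces, starting at $x_i$. The lifts have bounded length, and $\rho$ is bounded below on them. Stopping each lift when $\rho$ first equals $2$ gives a contradiction. This proves the claim.

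Decrease $s_1$ so that $2C_2s_1<s/4$ and $2s_1\le s_0$. The interior gradient estimate and (5.3) give
$$|\nabla u|(y)\le C\rho(y)^{\mu-1}\|\nabla u\|_{L^2}$$
at points $y\in M_k\cap B_{s/2}$ with $0<\rho(y)\le2s_1$. Thus $u$ changes by at most $C\rho(x)^\mu\|\nabla u\|_{L^2}$ along a path from the claim.

Concatenate such paths and sum the resulting geometric series. For every $x\in B_{s/4}\cap\operatorname{reg}M_k$, we obtain a point $x^*\in M_k\cap B_{s/2}$, independent of $u$, such that
$$\rho(x^*)\ge s_1,\qquad|u(x)-u(x^*)|\le C\|\nabla u\|_{L^2}.\tag{5.5}$$

### Step 4. Separating the sheets

Choose a unit normal on $\operatorname{reg}M$, and use it to order the $m$ sheets of $M_k$ over compact subsets of $\operatorname{reg}M$.

Take a cutoff (2.2) for $\operatorname{sing}M\cap\overline B_{2s}$. Transplant it to the $j$-th sheet, and extend it by zero to the rest of $M_k\cap B_s$. Letting the cutoff vary sufficiently slowly with $k$, we obtain functions $0\le f_k^j\le1$ with $\|\nabla f_k^j\|_{L^2}\to0$. Over any fixed compact subset of $B_s\cap\operatorname{reg}M$, the function $f_k^j$ equals $\delta_{ij}$ on the $i$-th sheet for large $k$.

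Let $u_k^j$ minimize the Dirichlet energy in $f_k^j+W_0^{1,2}(B_s\cap\operatorname{reg}M_k)$. The minimizer exists by (5.1). It is harmonic, takes values in $[0,1]$, and satisfies
$$\|\nabla u_k^j\|_{L^2}\to0,\qquad\|u_k^j-f_k^j\|_{L^2}\to0.$$
By interior estimates, $u_k^j\to\delta_{ij}$ locally uniformly on the $i$-th sheet.

For large $k$, all the points $x^*$ in (5.5) lie on sheets over one fixed compact subset of $B_s\cap\operatorname{reg}M$. Therefore, at every point of $B_{s/4}\cap\operatorname{reg}M_k$, the continuous map $(u_k^1,\dots,u_k^m)$ is within $1/4$ of a standard basis vector of $\mathbb R^m$.

The index of this basis vector is constant on each component. Let $M_k^j$ be the closure in $B_{s/4}$ of the union of the components with index $j$. By (F2), the $M_k^j$ are disjoint minimal hypersurfaces whose union is $M_k\cap B_{s/4}$.

Over each compact subset of $B_{s/4}\cap\operatorname{reg}M$, the hypersurface $M_k^j$ is eventually exactly the $j$-th sheet. No mass concentrates on $\operatorname{sing}M$, because $|M_k|\to m|M|$. Hence $|M_k^j|\to|M\cap B_{s/4}|$. This proves Proposition 5.1. ∎

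### Proof of Theorem 1 when the areas are bounded

Dey's theorem gives $|M_k|\to m|M|$ along a subsequence. Pass to a further subsequence along which the 1-Lipschitz stability radii converge uniformly to a function $r_\infty$. Put $\mathcal Y=M\cap\{r_\infty=0\}$.

If $\mathcal Y$ contained $p$ points, then (2.1) would fail in $p$ disjoint balls for large $k$. So $\mathcal Y$ has at most $p-1$ points. Every other point of $M$ is the centre of a ball in which $M_k$ is $\alpha$-stable for all large $k$, and Proposition 5.1 applies there. ∎

## 6. Proof of Corollary 3

**(a)** For $n=2$ the cone is smooth, so it is a plane. For $n\ge3$, its link $\Gamma$ is a minimal hypersurface of $S^n$. Separating variables in the stability inequality and using the sharp radial Hardy constant gives
$$\int_\Gamma\big(|\nabla\varphi|^2-|A|^2\varphi^2\big)\ge-\frac{(n-2)^2}{4}\int_\Gamma\varphi^2.$$
Since $\operatorname{Ric}_{S^n}=n-1$, this says that $\lambda_1(\Gamma)\ge-n^2/4$. Theorem 2 now bounds $\mathcal H^{n-1}(\Gamma)=n\,\mathcal H^n(\mathbf C\cap B_1)$ in terms of $n$ alone.

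**(b)** Consider a convergent blow-down sequence $R_k^{-1}M$. By (F2), (F3) and the constancy theorem, its limit is $m|\mathbf C|$ for a stable cone $\mathbf C$. Apply Proposition 5.1 at the vertex. For some $c>0$ and all large $k$, the set $M\cap B_{cR_k}$ splits into $m$ pieces, each of which converges after rescaling to $\mathbf C$ with multiplicity one.

Fix $R$ and a compact set $S\subset B_R\cap\operatorname{reg}M$. Since $\operatorname{reg}M$ is connected, $S$ lies in a compact connected subset of it. So for large $k$, the set $S$ lies in a single piece. Apply monotonicity to that piece and let $k\to\infty$. This gives
$$\mathcal H^n(S)\le\mathcal H^n(\mathbf C\cap B_1)\,R^n.$$
Taking the supremum over $S$ and using (a), we obtain
$$\mathcal H^n(M\cap B_R)\le\mathcal H^n(\mathbf C\cap B_1)\,R^n\le C(n)R^n.$$
Taking $R=R_k\to\infty$ in the first inequality shows that $m=1$. ∎
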